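# Self-similar resolution and the threshold of blow-up for the focusing wave equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the late-time behaviour of every global solution of $u_{tt}-\Delta u=|u|^{p-1}u$ in $\mathbb R^{1+3}$, $3\le p<5$, with compactly supported finite-energy data. No smallness, symmetry or a priori bound is assumed. Every such solution scatters in the energy norm, and at the scaling-critical level it resolves, along subsequences of any sequence of times, into finitely many Lorentz-boosted self-similar solutions. Finite-time blow-up is an open condition, and every solution on the threshold between blow-up and critical scattering is global and carries at least one self-similar profile.

## 1. Introduction

We study real solutions of
$$\Box u:=u_{tt}-\Delta u=f(u):=|u|^{p-1}u,\qquad x\in\mathbb R^3,\quad 3\le p<5. \tag{1}$$
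Write $F(u)=|u|^{p+1}/(p+1)$, $\vec u=(u,u_t)$, $\mathcal H^\nu=\dot H^\nu\times\dot H^{\nu-1}$, and
$$a=\frac2{p-1},\qquad \alpha=1-a\in[0,\tfrac12),\qquad \nu_c=\tfrac12+\alpha,\qquad q_c=\frac3a .$$
The norms of $\mathcal H^{\nu_c}$ and $L^{q_c}$ are scale invariant. "Global" means global forward in time.

### Previous results

Szpak [Sz], building on John's decay estimate [J], found the universal late-time tail of small radial solutions. Luk and Oh [LO] give a general theory of tails for solutions already known to decay.

Large global solutions need not decay this fast. For $p=3$, Bizoń and Zenginoğlu [BZ] observed numerically that $\sqrt2/t$ governs the threshold of blow-up. Stable manifolds near this solution were constructed for hyperboloidal data in [DZ, BD].

Duyckaerts and Negro [DN] gave the first global non-scattering solutions with Cauchy data in the critical space for a power $p\ne5$. Their examples are explicit, radial, not compactly supported, and have $p=3$. They conjectured that every global non-scattering cubic wave is asymptotically self-similar (Conjecture 1), and that every global cubic wave is bounded in $\mathcal H^\nu$ for $\frac12<\nu\le1$ (Conjecture 3).

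For general large data in our range, the known results are conditional: radial solutions bounded in $\mathcal H^{\nu_c}$ scatter [Sh, DL]. For $p=5$, soliton resolution is known in the radial case [DKM], and along sequences of times for bounded nonradial solutions [DJKM, CHS1]. There the profiles can depend on the sequence [CHS2].

### Setting

Fix $R>0$. Let $X$ be the space of $(u_0,u_1)\in H^1\times L^2$ supported in $|x|\le R$. We prescribe the data at time $t_0=R+1$, so that $u$ is supported in $|x|\le t-1$.

Let $\tau=\sqrt{t^2-|x|^2}$, and let $\mathbb H=\{\tau=1,\ t>0\}$ be hyperbolic space. Its isometries are Lorentz transformations. Put $o=(1,0)$ and $\rho(y)=d(o,y)$. Define
$$U(s,y)=e^{as}u(e^sy),\qquad y\in\mathbb H .$$
Let $Y$ be the completion of $C_c^\infty(\mathbb H)$ in the norm $\|\phi\|_Y^2=\int|\nabla\phi|^2-(1-\alpha^2)\phi^2$. The set of *profiles* is
$$\mathcal Q=\{Q\in Y:\ -\Delta_{\mathbb H}Q-(1-\alpha^2)Q=f(Q)\}.$$
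Each profile gives a self-similar solution $S_Q=\tau^{-a}Q((t,x)/\tau)$ of (1) in $|x|<t$, which we extend by zero. Up to isometry there is exactly one positive profile $Q_*$, which we take radial [MS]. For $p=3$, $Q_*=\sqrt2/\cosh\rho$ and $S_{Q_*}=\sqrt2/t$.

### New results

**Theorem 1 (resolution).** *Let $u$ be any global solution of (1) with data in $X$.*

*(a) There is a free wave $u_+$ such that $\|\vec u(t)-\vec u_+(t)\|_{\mathcal H^\nu}\to0$ for all $\nu_c<\nu\le1$.*

*(b) The pair $(U,U_s)$ is bounded in $Y\times L^2$. Every sequence $s_n\to\infty$ has a subsequence along which*
$$\Big\|U(s_n)-\sum_{i=1}^JQ_i\circ\Lambda_{i,n}^{-1}\Big\|_{L^q(\mathbb H)}\to0\qquad(2<q<6).$$
*Here $0\le J<\infty$, $Q_i\in\mathcal Q\setminus\{0\}$, and the isometries satisfy $d(\Lambda_{i,n}o,\Lambda_{j,n}o)\to\infty$ for $i\neq j$.*

*(c) As $t\to\infty$, $\ \inf_{Q\in\mathcal Q}\|u(t)-S_Q(t)\|_{L^{q_c}(\mathbb R^3)}\to0$.*

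*(d) If $u$ scatters in $\mathcal H^{\nu_c}$, then $J=0$ for every sequence. Otherwise $J\ge1$ for every sequence.*

*(e) If $u$ is radial, there is a single radial $Q\in\mathcal Q$ such that $U(s)\to Q$ in $L^{p+1}$ and $\|u(t)-S_Q(t)\|_{q_c}\to0$.*

Split $X=\mathcal S\sqcup\mathcal T\sqcup\mathcal B$. Data in $\mathcal S$ scatter in $\mathcal H^{\nu_c}$, and data in $\mathcal B$ blow up in finite time. By Theorem 1, $\mathcal T$ corresponds to the global solutions with $J\ge1$.

**Theorem 2 (threshold).**

*(a) The set $\mathcal B$ is open. Hence $\partial\mathcal S\cup\partial\mathcal B\subset\mathcal T$, and every path from $\mathcal S$ to $\mathcal B$ meets $\mathcal T$. Every $(u_0,u_1)\in X$ with $u_0\ne0$ has a positive multiple in $\mathcal T$.*

*(b) For large $R$, there is a relatively open subset of $\mathcal T$, containing smooth radial data, on which $J=1$ and $Q_1=\pm Q_*$ up to isometry.*

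*(c) For data in $\mathcal T$ that are odd in $x_1$, we have $J\ge2$ for every sequence, and $\|u(t)\|_{q_c}\to0$.*

In the scattering case, Szpak's formula holds without smallness or symmetry.

**Theorem 3 (tail).** *For smooth data in $\mathcal S$, the limit $G(\sigma,\omega)=\lim_{r\to\infty}ru(r+\sigma,r\omega)$ exists. Put $A(\omega)=\int f(G(\sigma,\omega))\,d\sigma$. Then, uniformly as $t-|x|\to\infty$,*
$$u(t,x)=\frac{2^{p-2}}{4\pi\,\tau^{2(p-2)}}\int_{S^2}A(\omega)(t-x\cdot\omega)^{p-3}d\omega+o\big(t^{-1}(t-|x|)^{2-p}\big).$$

For compactly supported data, Theorem 1 proves Conjecture 3 of [DN]. It also proves the $L^3$ asymptotics and the convergence to a free wave in their Conjecture 1, except that in the nonradial case the profile may depend on the subsequence. Theorem 2(c) shows that the profile in that conjecture cannot be required to be nonzero. To my knowledge, even the existence of global non-scattering solutions with data in the critical space is new for $3<p<5$. We do not treat general data in $\mathcal H^{\nu_c}$, or the remaining assertions of their conjectures.

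### Method

Hyperbolic similarity variables [T], the monotone energy (compare [AM]) and the concavity argument [Le] are classical. For $p>3$ the equation for $U$ is a damped Klein–Gordon equation, analogous to those in [Fe, BRS]. The proof adds three ingredients.

- Fluxes through null hyperplanes are nonnegative whatever the sign of the potential energy. This turns averaged bounds into uniform ones, beyond the range $p\le3$ of Cazenave's argument [C] (§3).
- For $p=3$ there is no spectral gap. We use a virial identity with a slow cutoff in amplitude (§4).
- For $p=3$ there is also no damping. We prove that non-radiating limits are stationary, by mapping them to a Rindler wedge and applying a Carleman estimate (§5). The role of non-radiating solutions comes from [DKM]. For unique continuation from null boundaries, compare [IK, AS].

## 2. Preliminaries

We use the following known facts.

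**(F1) Cauchy theory** (see [LS]). Data in $X$ have a unique maximal solution with $\vec u\in C([t_0,T_+);H^1\times L^2)$ and $u\in L^5_{\rm loc}L^{10}$. It depends continuously on the data, has finite speed of propagation, and is unbounded in $H^1\times L^2$ if $T_+<\infty$. Smooth data give classical solutions. The set $\mathcal S$ is open and contains $0$, and its solutions lie in $L^{2(p-1)}_{t,x}$.

**(F2) Linear estimates.** For zero data,
$$\|w\|_{L^5L^{10}}+\|w\|_{L^8}\le C\|\Box w\|_{L^1L^2},\qquad \|w\|_{L^4}+\|\vec w\|_{L^\infty\mathcal H^{1/2}}\le C\|\Box w\|_{L^{4/3}}.$$
Nonzero data add their $\mathcal H^1$ and $\mathcal H^{1/2}$ norms, respectively. For zero data, the energy flux through any spacelike graph $t=h(x)$ is at most $C\|\Box w\|_{L^1L^2}^2$. This flux dominates $\frac12\int|\nabla[w(h(x),x)]|^2dx$.

**(F3)** [MS]. With $D^2=-\Delta_{\mathbb H}-1\ge0$, we have $\|\phi\|_q\le C_q\|D\phi\|_2$ for $2<q\le6$.

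**(F4)** [T]. The operator $K(\sigma)=\sin(\sigma D)/D$ is given by $K(\sigma)\phi(y)=(4\pi\sinh\sigma)^{-1}\int_{d(y,y')=\sigma}\phi$. It satisfies
$$\|K(\sigma)\|_{L^{4/3}\to L^4}\le C(1+\sigma)^{1/2}(\sinh\sigma)^{-1/2}\le\kappa(\sigma):=C'\sigma^{-1/2}e^{-\sigma/3}.$$

**(F5)** [KRS]. Let $\mathcal P$ be a constant-coefficient operator on $\mathbb R^{1+3}$ with principal part $\Box$. Then $\|w\|_4\le C\|\mathcal Pw\|_{4/3}$ for $w\in W^{2,4/3}$, with $C$ independent of the complex lower-order coefficients.

We derive identities and local estimates for classical solutions. They extend to data in $X$ by approximation on compact sets, using (F1) and (F2).

In §§4–6, $u$ is a fixed global solution, and constants may depend on it. Fix an integer $s_0>\log t_0$. Since $t-|x|=e^{s-\rho}$, the function $U$ is supported in $\rho\le s$. Since $\Box=\tau^{-2}(\partial_s^2+2\partial_s-\Delta_{\mathbb H})$,
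$$U_{ss}+2\alpha U_s+(D^2+\alpha^2)U=f(U),\qquad s\ge s_0. \tag{2}$$
With $I(\phi)=\frac12\|\phi\|_Y^2-\int F(\phi)$, we have
$$\mathcal E(s):=\tfrac12\|U_s\|_2^2+I(U),\qquad \mathcal E'=-2\alpha\|U_s\|_2^2. \tag{3}$$

Choose a maximal $1$-separated set $\{y_j\}\subset\mathbb H$ and put $\rho_j=\rho(y_j)$. Then
$$\sum_j\|\phi\|_{H^1(B(y_j,3))}^q\le C_q\|\phi\|_Y^q\qquad(q>2;\ \text{also }q=2\text{ if }p>3). \tag{4}$$
For $p>3$ this is clear, because $Y=H^1$. For $p=3$ and $q\le 6$, write $\phi=\psi+D^2\psi$ with $\psi=(-\Delta_{\mathbb H})^{-1}\phi$. The spectral theorem gives $\|D^2\psi\|_{H^1}+\|D\psi\|_2\le C\|D\phi\|_2$. By (F3), $\psi$ and $\Delta\psi$ are bounded in $L^q$, so interior elliptic estimates give (4). Larger $q$ follow at once.

Put $m_\phi(y)=\|\phi\|_{L^{p+1}(B(y,1))}$. By (4) with $q=p$, for every measurable $E$,
$$\int_E|\phi|^{p+1}\le C\|\phi\|_Y^p\sup_{d(y,E)\le1}m_\phi(y). \tag{5}$$

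## 3. A local estimate from null energy

**Proposition 4.** *Let $\Omega'\Subset\Omega\subset\mathbb R^{1+3}$ be bounded open sets. Let $u$ solve (1) in $\Omega$, with $n:=\|u\|_{H^1(\Omega)}\le M$ and $\|u\|_{L^{p+1}(\Omega)}\le M$. Then*
$$\|u\|_{L^5L^{10}(\Omega')}+\|u\|_{L^8(\Omega')}+\sup_\Sigma\|u|_\Sigma\|_{H^1(\Sigma\cap\Omega')}\le C(M,\Omega,\Omega')\,n,$$
*where $\Sigma$ ranges over spacelike graphs, parametrized by $x$.*

*Proof.* For $|\omega|=1$ let $L=\partial_t+\omega\cdot\nabla$. Then
$$\partial_t(u_t\,Lu)-\operatorname{div}(\nabla u\,Lu)=L\big(\tfrac12u_t^2-\tfrac12|\nabla u|^2+F(u)\big).$$
Multiply by $\chi\cdot\theta(t-\omega\cdot x)$, where $0\le\chi\in C_c^\infty(\Omega)$ and $0\le\theta\le1$. Since $L$ annihilates $t-\omega\cdot x$, integration by parts gives
$$\int\chi\,\theta'(t-\omega\cdot x)\,(Lu)^2\le C_\chi\int_\Omega\big(|\partial u|^2+F(u)\big)\le C .$$
Take $\theta'$ to be $\ell^{-1}$ times the indicator of an interval of length $\ell$, and sum over $\omega=\pm e_i$. For all spacetime cubes $K_\ell$ of side $\ell$ in a fixed compact subset of $\Omega$, we obtain
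$$\int_{K_\ell}|\partial u|^2\le C\ell .$$
By Poincaré's inequality, the means of $u$ over $K_\ell$ and $K_{2\ell}$ differ by at most $C\ell^{-1/2}$. Summing dyadically gives $\int_{K_\ell}u^2\le C\ell^3$.

Hence the rescaled solution $v=\ell^au(X_0+\ell\,\cdot)$ satisfies
$$\|v\|^2_{H^1((-10,10)^4)}\le C\ell^{2a-1},$$
uniformly for $X_0$ in a compact subset of $\Omega$. As $a>\frac12$, we can fix $\ell$, independent of $u$, so that this is small.

Choose a time in $(-2,-1)$ at which the $H^1\times L^2$ norm of $\vec v$ on $(-10,10)^3$ is at most $C\|v\|_{H^1}$. Cut off these data and apply small-data theory and finite speed of propagation. This gives $\|v\|_{L^5L^{10}((-1,1)^4)}\le C\|v\|_{H^1}$.

By covering, $\|u\|_{L^5L^{10}}\le Cn$ on each compact subset of $\Omega$. Therefore $\|\Box(\chi u)\|_{L^1L^2}\le C(n+n^p)\le Cn$, and (F2) finishes the proof. ∎

## 4. Uniform bounds

Put $\mathcal N=\|U_s\|_2^2+\|U\|_Y^2+\|U\|_{p+1}^{p+1}$ and $k_0=s_0+3$.

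**Lemma 5.** $\ \sup_{k\ge k_0}\int_{k-2}^{k+2}\mathcal N\,ds<\infty$.

*Proof.* We construct a function $P(s)$ with $0\le P\le C\mathcal N$ such that $\tilde P=P+2\alpha\int_{s_0}^sP$ satisfies
$$\tilde P''\ge\frac98\,\frac{(\tilde P'-2\alpha P(s_0))^2}{\tilde P}+\frac18\mathcal N-3\mathcal E(s_0). \tag{6}$$
The quotient is read as zero where $\tilde P=0$.

*Inequality (6) suffices.* Choose $B>P(s_0)$ so large that $P\ge B$ implies $\frac18\mathcal N-3\mathcal E(s_0)\ge1$. If $P$ exceeds $B$, then $P>B$ and $P'>0$ at some time. Both inequalities persist, because $P''+2\alpha P'=\tilde P''\ge1$ while they hold. Thus $\tilde P'\to\infty$, and $\tilde P\tilde P''\ge\frac{17}{16}\tilde P'^2$ for large $s$. Then $\tilde P^{-1/16}$ is positive, concave and strictly decreasing on a half-line, which is impossible. So $P\le B$. Testing (6) against translates of a bump function proves the lemma.

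*The case $p>3$.* Take $P=\frac12\|U\|_2^2$. By (2) and (3),
$$\tilde P''=\tfrac52\|U_s\|_2^2+\tfrac12\|U\|_Y^2+\tfrac{p-2}{p+1}\|U\|_{p+1}^{p+1}+6\alpha\int_{s_0}^s\|U_s\|_2^2-3\mathcal E(s_0).$$
By Cauchy–Schwarz,
$$(\tilde P'-2\alpha P(s_0))^2\le2\tilde P\Big(\|U_s\|_2^2+2\alpha\int_{s_0}^s\|U_s\|_2^2\Big).$$
These two formulas give (6).

*The case $p=3$.* We first show that, for a small absolute constant $\delta_0$ and compactly supported $\phi\in H^1$,
$$\int_{|\phi|\le\delta_0}\frac{|\nabla\phi|^2+\phi^2}{\log^2|\phi|}\le C\big(\|\phi\|_Y^2+\|\phi\|_4^4\big). \tag{7}$$
Write $\ell=\log|\phi|$. For $|\phi|\le\delta_0$ put $\Phi(\phi)=\phi^2(1+\frac1{2\ell})$ and $w(\phi)=1-\frac1{8\ell^2}$. For $|\phi|>\delta_0$ put $\Phi=\Phi(\delta_0)$ and $w=1$. Since $\Delta\rho=2\coth\rho\ge2$,
$$2\int\Phi(\phi)\le\int|\nabla\Phi(\phi)|\le\int w|\nabla\phi|^2+\frac{\Phi'^2}{4w}.$$
For $|\phi|\le\delta_0$ we have $\Phi'=2\phi(1+\frac1{2\ell}-\frac1{4\ell^2})$, so
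$$2\Phi-\frac{\Phi'^2}{4w}=\phi^2\Big(1+\frac1{8\ell^2}+O(|\ell|^{-3})\Big)\ge\phi^2\Big(1+\frac1{16\ell^2}\Big).$$
For $|\phi|>\delta_0$ the left side is nonnegative, hence at least $\phi^2-\delta_0^{-2}\phi^4$. This proves (7).

Let $\varepsilon$ be small. Since $\int d\ell/|\ell|$ diverges, there is a smooth nondecreasing function $\vartheta(\ell)$ with
$$\vartheta=0\text{ near }-\infty,\qquad \vartheta=1\text{ on }[-1/\varepsilon,\infty),\qquad \vartheta'\le\varepsilon/|\ell| .$$
With $\vartheta=\vartheta(\log|U|)$, define
$$g(U)=\vartheta U,\qquad \Gamma(U)=\int_0^Ug,\qquad h(U)=(\tfrac54-\vartheta)^{1/2}U,\qquad P=\int\Gamma(U).$$
Because $g$ vanishes near zero, $P\le C_\varepsilon\|U\|_4^4$. Also $h^2=\frac54U^2-gU$ and $h'^2\le\frac54-g'+\vartheta'^2$. Hence $\|h(U)\|_Y^2\ge0$ gives
$$\int\big(g'|\nabla U|^2-gU\big)\le\tfrac54\|U\|_Y^2+\int\vartheta'^2|\nabla U|^2 .$$
Insert this in $P''=\int g'U_s^2-g'|\nabla U|^2+gU+gU^3$, and add the identity $0=\frac32\|U_s\|_2^2+\frac32\|U\|_Y^2-\frac34\|U\|_4^4-3\mathcal E$. We get
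$$P''\ge\int(g'+\tfrac32)U_s^2+\tfrac14\|U\|_Y^2+\tfrac14\|U\|_4^4-3\mathcal E-\int_{|U|\le e^{-1/\varepsilon}}\big(\vartheta'^2|\nabla U|^2+U^4\big).$$
By (7), the last integral is at most $C\varepsilon^2\mathcal N$, with $C$ absolute.

Finally, $\vartheta\le g'\le\vartheta+\varepsilon^2$ and $\vartheta$ is monotone, so $g^2=\int_0^U2gg'\le2(\vartheta+\varepsilon^2)\Gamma$. By Cauchy–Schwarz, $\frac98P'^2\le P\int(g'+\frac{11}8)U_s^2$. For small $\varepsilon$ this gives (6). ∎

**Cells.** Let $C_{kj}=(k-2,k+2)\times B(y_j,3)$ and $n_{kj}=\|U\|_{H^1(C_{kj})}$, for $k\ge k_0$. By Lemma 5, (4) and Minkowski's inequality,
$$\sup_k\sum_jn_{kj}^q<\infty\qquad(q>2;\ \text{also }q=2\text{ if }p>3). \tag{8}$$
Let $\Lambda_j$ be the boost taking $o$ to $y_j$. The solution $u_{kj}=e^{ak}u(e^k\Lambda_j\,\cdot)$ represents $U|_{C_{kj}}$ on the fixed set $\Omega=\{|s|<2,\ \rho<3\}$. Apply Proposition 4 to it, with $\Omega'=\{|s|<\frac32,\ \rho<2\}$.

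The trace bound gives $\|U(s)\|_{H^1(B(y_j,2))}\le Cn_{kj}$ for $|s-k|\le1$. By (8), $\|U(s)\|_{p+1}$ is bounded. Then (3) gives
$$M:=\sup_{s\ge s_0}\big(\|U(s)\|_Y+\|U_s(s)\|_2\big)<\infty. \tag{9}$$

Put $\mu_{kj}=\|f(u_{kj})\|_{L^1L^2(\Omega')}+\|f(u_{kj})\|_{L^{4/3}(\Omega')}$. Proposition 4 and Hölder's inequality give
$$\mu_{kj}\le C\|U\|^\theta_{L^{p+1}(C_{kj})}\,n_{kj}^{p-\theta}. \tag{10}$$
This holds for all small $\theta\ge0$, and also for $\theta=1$ when $p=3$.

## 5. All limits are stationary

**Proposition 6.** *For any $s_n\to\infty$ and any isometries $\Lambda_n$, a subsequence of $U_n(s,y)=U(s_n+s,\Lambda_ny)$ converges to a time-independent $Q\in\mathcal Q$. The convergence holds in $C_{\rm loc}(\mathbb R;L^{p+1}_{\rm loc})$, and weakly in $Y$ for each $s$.*

*Proof.* By (9), Rellich's theorem and Arzelà–Ascoli, a subsequence converges in this sense to a solution $W$ of (2) on $\mathbb R\times\mathbb H$ that obeys (9). We must show $W_s=0$.

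If $p>3$, then (3) and (9) give $\int^\infty\|U_s\|_2^2\,ds<\infty$, and we are done. So let $p=3$.

**Step 1: $W$ does not radiate.** Cutting off $U$ near $s_0$, we have
$$U(s)=\int_{s_0}^sK(s-\sigma)F_1(\sigma)\,d\sigma\qquad(s\ge s_0+1). \tag{11}$$
Here $F_1\in L^\infty L^{4/3}$ is supported in $\rho\le\sigma$ and equals $U^3$ for $\sigma\ge s_0+1$.

Let $V_T$ be the free wave on $\mathbb H$ with the same data as $U$ at time $T$. Then
$$U(s)=V_T(s)+\int_s^TK(\sigma-s)U^3(\sigma)\,d\sigma .$$
By (9) and (F4), we may take a weak limit as $T\to\infty$. The same formula then holds with $T=\infty$ and a free wave $V$ with data in $Y\times L^2$.

Such a wave satisfies $\|V(s)\|_4\to0$. Indeed, by (F3) and density it suffices to consider $C_c^\infty$ data. For these, $V=O(e^{-s})$ on a support of volume $O(e^{2s})$.

For each $\sigma$, $U_n^3(\sigma)\rightharpoonup W^3(\sigma)$ in $L^{4/3}$. Dominated convergence now gives
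$$W(s)=\int_0^\infty K(\sigma)W^3(s-\sigma)\,d\sigma=\int_0^\infty K(\sigma)W^3(s+\sigma)\,d\sigma. \tag{12}$$

**Step 2: an exterior bound.** Use the half-space model $\{z>0,\ \xi\in\mathbb R^2\}$, with metric $z^{-2}(dz^2+d\xi^2)$. Put
$$b(s,L)=\|W(s)\|_{L^4(\log z<L-s)}.$$
Since $\log z$ is $1$-Lipschitz, (12) gives
$$b(s,L)\le\int_0^\infty\kappa(\sigma)\,b(s-\sigma,L)^3\,d\sigma. \tag{13}$$
A layer $\{r<\log z<r+\delta\}$ meets each unit ball in measure $O(\delta)$. By Hölder's inequality and (4),
$$b(s,L+\delta)\le b(s,L)+C\delta^{1/12}. \tag{14}$$
Also $W\in C(\mathbb R;L^4)$ by (9), so $b$ is bounded and continuous.

Fix $\eta>0$ with $\eta^2\int\kappa(\sigma)e^{\sigma/6}d\sigma\le\frac1{16}$. For $s\ge0$, the part $\sigma>s$ of (13) is at most $\int_0^\infty\kappa(\sigma)b(-\sigma,L)^3d\sigma$. This tends to zero as $L\to-\infty$. A continuity argument therefore gives $L_0$ with $b(s,L_0)\le\eta$ for all $s\ge0$.

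Fix $\delta$ with $C\delta^{1/12}\le\eta$, and $T_0$ with $(\sup b)^3\int_{T_0}^\infty\kappa\le\eta/2$. Suppose $b(\cdot,L)\le\eta$ on $[s_1,\infty)$. By (14), $b(\cdot,L+\delta)\le2\eta$ there. By (13), $b(\cdot,L+\delta)\le\eta$ on $[s_1+T_0,\infty)$.

By induction, for $L\ge0$ we have $b(s,L)\le\eta$ whenever $s\ge s_L:=C(1+L)$. Then (13) and the choice of $\eta$ give $b(s,L)\le Ce^{-(s-s_L)/6}$ for $s\ge s_L$. The second formula in (12) gives the same estimates with time reversed. Thus
$$\iint_{\log z<L-|s|}W^4\le C(1+L),\qquad L\ge0. \tag{15}$$

**Step 3: passage to a wedge.** Put $T=z\sinh s$ and $Z=z\cosh s$. This maps $\mathbb R\times\mathbb H$ conformally onto the wedge $\{Z>|T|\}$ of Minkowski space, with coordinates $(T,Z,\xi)$. Let $\phi=W/z$ in the wedge and $\phi=0$ outside it. The volume form is $z^4\,ds\,dy$, so (15) gives
$$\int_{Z<B}\phi^4\le C\log(2+B). \tag{16}$$

Let $E_\pm$ be the retarded and advanced fundamental solutions of $\Box$. The Minkowski interval between two points of the wedge is $2zz'(\cosh(s-s')-\cosh d(y,y'))$. Hence (12) says that $\phi=E_+*\phi^3=E_-*\phi^3$ in the wedge. By causality,
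$$\phi=E_\pm*\phi^3\quad\text{on the whole half-space }\{\pm T<Z\}.$$

These convolutions are locally absolutely integrable. Indeed, if $\chi$ is bounded with compact support, then $E_\mp*|\chi|$ is $O((1+|T|)^{-1})$ and is supported in $|(Z,\xi)|\le|T|+C$. This support meets $\{|T|<Z,\ B<Z<2B\}$ in volume $O(B^2)$. So the $L^4$ norm of $E_\mp*|\chi|$ there is $O(B^{-1/2})$, which is summable against (16) over dyadic $B$.

By Fubini's theorem, the distribution $\mathcal D=\Box\phi-\phi^3$ vanishes on both half-spaces. It is therefore supported on the edge $\{T=Z=0\}$.

Let $\chi$ be a test function vanishing on the edge. Let $\chi_\varepsilon$ be its product with a standard cutoff to the $\varepsilon$-neighbourhood of the edge. Then $\Box\chi_\varepsilon=O(\varepsilon^{-1})$ on a set of measure $O(\varepsilon^2)$. Since $\phi\in L^4_{\rm loc}$,
$$\langle\mathcal D,\chi\rangle=\langle\mathcal D,\chi_\varepsilon\rangle=O(\varepsilon^{1/2})\to0 .$$
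So $\langle\mathcal D,\chi\rangle$ depends only on the restriction of $\chi$ to the edge.

A translation of $s$ is a boost $\Lambda$ fixing the edge pointwise. Thus $\mathcal D\circ\Lambda=\mathcal D$, and $\zeta=\phi\circ\Lambda-\phi$ satisfies
$$\Box\zeta=\mathcal V\zeta\ \text{ on all of }\mathbb R^{1+3},\qquad \mathcal V=(\phi\circ\Lambda)^2+(\phi\circ\Lambda)\phi+\phi^2 .$$

**Step 4: unique continuation.** By (16), $e^{-\lambda Z}\zeta\in L^4$ and $e^{-\lambda Z}\mathcal V\in L^2$ for every $\lambda>0$. We claim that
$$\|e^{-\lambda Z}\zeta\|_4\le C\|e^{-\lambda Z}\mathcal V\zeta\|_{4/3}, \tag{17}$$
with $C$ independent of $\lambda$.

To see this, apply (F5) with $\mathcal P=e^{-\lambda Z}\Box e^{\lambda Z}$ to $\chi(\xi/B)e^{-\lambda Z}\zeta_\varepsilon$, where $\chi$ is a cutoff and $\zeta_\varepsilon$ is a mollification. This function lies in $W^{2,4/3}$. The first and second derivatives of $\chi(\xi/B)$, multiplied by $e^{-\lambda Z/2}$, are bounded in $L^2(Z>|T|-1)$ uniformly in $B\ge1$. So the commutator is bounded in $L^{4/3}$ by
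$$C_\lambda\big\|e^{-\lambda Z/2}(|\zeta_\varepsilon|+|\nabla\zeta_\varepsilon|)\big\|_{L^4(|\xi|>B)}.$$
Letting $B\to\infty$ and then $\varepsilon\to0$ proves (17).

Suppose $\zeta=0$ for $Z<B$, as is true for $B=0$. Choose $B'>B$ with $C\|\mathcal V\|_{L^2(B<Z<B')}\le\frac12$. Absorbing this strip in (17) gives
$$\|\zeta\|_{L^4(Z<B')}\le2C\|e^{-\lambda(Z-B')}\mathcal V\zeta\|_{L^{4/3}(Z>B')}\to0\qquad(\lambda\to\infty).$$
So $\zeta=0$ for $Z<B'$. Hence $\zeta=0$ everywhere, and $W$ is independent of $s$. ∎

## 6. Proof of Theorem 1

### Part (b)

Profiles satisfy $\|Q\|_Y^2=\int|Q|^{p+1}$. By (5), there is $\eta_0>0$ such that
$$\sup m_Q\ge3\eta_0\quad\text{whenever }Q\in\mathcal Q,\ 0<\|Q\|_Y\le M. \tag{18}$$
Passing to subsequences, successively choose mutually divergent isometries $\Lambda_{i,n}$ with $U(s_n)\circ\Lambda_{i,n}\rightharpoonup Q_i\neq0$. Proposition 6 gives $Q_i\in\mathcal Q$. By (9) and (18), the process stops after finitely many steps.

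Let $r_n$ be the remainder. Then $r_n\circ\Lambda_n\rightharpoonup0$ for every sequence of isometries $\Lambda_n$. If $\Lambda_no$ stays within bounded distance of some $\Lambda_{i,n}o$, this holds by construction. Otherwise a nonzero weak limit would extend the process.

Thus $\sup m_{r_n}\to0$. By (5), $r_n\to0$ in $L^{p+1}$, and interpolation gives convergence for $2<q<6$. Expanding the $Y$ norm also gives
$$\sum_iI(Q_i)\le\mathcal E(s_0). \tag{19}$$

### Part (c)

Given $t_n\to\infty$, put $s_n=\log t_n$. Let $Q$ be the limit in Proposition 6 with $\Lambda_n=\mathrm{id}$. A change of variables gives
$$\|u(t_n)-S_Q(t_n)\|_{q_c}^{q_c}=\int_{\mathbb H}\big|U(s_n-\log\cosh\rho,y)-Q(y)\big|^{q_c}\frac{dy}{\cosh\rho}.$$
On the support of $u(t_n)$ we have $s\ge s_n/2$. The slice $t=t_n$ is spacelike in the frame of every cell. By Proposition 4 and (8), the shell $N\le\rho\le N+1$ therefore contributes at most $Ce^{-N}$.

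On bounded sets, $U_n\rightharpoonup Q$ in spacetime $H^1$, so the traces converge in $L^2$. They are bounded in $L^6$, and $q_c<6$. Hence the integral tends to zero.

### Parts (a) and (d)

Call $u$ *decaying* if $\liminf\|U(s)\|_{p+1}=0$.

**Lemma 7.** *For every $\varepsilon>0$, $\|U(s)\|_{L^{p+1}(\rho>\varepsilon s)}\to0$. If $u$ is decaying, then $\|U(s)\|_{p+1}\to0$.*

*Proof.* Let $0<\eta\le\eta_0$. There is $B$ such that every profile with $\|Q\|_Y\le M$ and $m_Q(o)\ge\eta$ has $m_Q(y)\ge2\eta_0$ for some $y\in B(o,B)$. Otherwise a local limit of such profiles would contradict (18).

Fix $L\ge 1$. By Proposition 6, the following holds for all large $s$ and all $0\le\ell\le L$: if $m_{U(s+\ell)}(y)\ge\eta$, then $m_{U(s)}(y')\ge\eta$ for some $y'$ within distance $B$ of $y$. Thus
$$R_\eta(s):=\sup\{\rho(y):m_{U(s)}(y)\ge\eta\}\quad\text{satisfies}\quad R_\eta(s+\ell)\le R_\eta(s)+B,$$
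with the convention $\sup\emptyset=-\infty$.

Since $B$ is independent of $L$, we get $\limsup R_\eta(s)/s\le0$. If $u$ is decaying, then $R_\eta=-\infty$ at arbitrarily late times, hence at all late times. Now apply (5) and let $\eta\to0$. ∎

**Lemma 8.** *There is $\gamma>\alpha$ such that $\sum_je^{\gamma\rho_j}\mu_{kj}\le C_\varepsilon e^{\varepsilon k}$ for every $\varepsilon>0$. If $u$ is decaying, this sum decays exponentially, and for $p=3$ so does $\|U(s)\|_4$.*

*Proof.* Below we define $\beta,c>0$ and a sequence $b_k\le Ce^{\beta k}$. For $0<\varepsilon<\beta$ it will satisfy
$$b_k\le Ce^{-ck}+C\sum_{k_0\le l\le k+2}e^{-c(k-l)}\big(\delta_lb_l+e^{\varepsilon l}\big),\qquad\delta_l\to0, \tag{20}$$
with the term $e^{\varepsilon l}$ absent in the decaying case.

After finitely many terms are moved into $Ce^{-ck}$, the operator acting on $b$ in (20) has norm at most $\frac12$ on each space $e^{\lambda k}\ell^\infty$, $\lambda\in\{-c/2,\varepsilon,\beta\}$. Iteration gives $b_k\le C_\varepsilon e^{\varepsilon k}$, and $b_k\le Ce^{-ck/2}$ in the decaying case.

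*The case $p=3$.* Take $\gamma=\beta=c=\frac16$ and $b_k=\sup_{k\le s\le k+1}\|e^{\beta\rho}U(s)\|_4$. We have $e^{\beta\rho}|K(\sigma)\phi|\le e^{\beta\sigma}K(\sigma)(e^{\beta\rho}|\phi|)$ and
$$\|e^{\beta\rho}U^3\|_{4/3}\le\|U\|^2_{L^4(\rho>\varepsilon s)}\|e^{\beta\rho}U\|_4+Ce^{\varepsilon s}.$$
So (20) follows from (11), (F4) and Lemma 7. In the decaying case no splitting in $\rho$ is needed. By (10) with $\theta=1$,
$$\sum_je^{\gamma\rho_j}\mu_{kj}\le C\max_{|l-k|\le2}b_l\,\Big(\sum_jn_{kj}^{8/3}\Big)^{3/4},$$
and (8) concludes this case.

*The case $p>3$.* Choose $\alpha/(p-2)<\beta<\alpha'<\alpha$. Put $c=\alpha'-\beta$, $\gamma=(p-2)\beta$ and $b_k=\sup_je^{\beta\rho_j}n_{kj}$.

Multiplication by $e^{\alpha s}$ conjugates the linear part of (2) to $\partial_s^2+D^2$. Hence its flow on $H^1\times L^2$ has norm at most $C(1+s)e^{-\alpha s}\le Ce^{-\alpha's}$.

Partition $\{s\ge k_0\}$ into sets $\Pi_{li}\subset[l,l+1)\times B(y_i,1)$. By (F2) in the frame of the cell, the source $1_{\Pi_{li}}f(U)$ produces a wave of $H^1\times L^2$ norm at most $C\mu_{li}$ for $l\le s\le l+1$. This wave reaches $C_{kj}$ only if $l\le k+2$ and $\rho_j\le\rho_i+k-l+6$. Therefore
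$$b_k\le Ce^{-ck}+C\sum_{k_0\le l\le k+2}e^{-c(k-l)}\sum_ie^{\beta\rho_i}\mu_{li}.$$
The terms with $\rho_i\le\varepsilon l$ contribute at most $Ce^{\varepsilon l}$ to the inner sum. For the other terms, use (10) with a small $0<\theta\le p-3$. By Lemma 7 and (8), they contribute at most
$$o(1)\,b_l\sum_in_{li}^{p-1-\theta}=o(1)\,b_l.$$
In the decaying case this last bound applies to all terms. This proves (20). Finally, $\sum_je^{\gamma\rho_j}\mu_{kj}\le Cb_k^{p-2}\sum_jn_{kj}^2$. ∎

Now let $3\le p<5$, and use the same partition. Let $v_{kj}$ be the retarded solution of $\Box v_{kj}=1_{\Pi_{kj}}f(u)$. We claim that
$$\sup_t\|\vec v_{kj}(t)\|_{\mathcal H^\nu}\le Ce^{(\nu_c-\nu)k}e^{(\nu-\frac12)\rho_j}\mu_{kj},\qquad\tfrac12\le\nu\le1. \tag{21}$$
The first factor comes from scaling. For $\nu=\frac12$, use (F2) and the Lorentz invariance of $L^{4/3}$.

For $\nu=1$, work in the frame of the cell. There the original time slices have a unit normal $\mathbf n$ of rapidity $\rho_j$. The vector $2\cosh\rho_j\,\partial_t-\mathbf n$ is future timelike, so the free stress tensor satisfies $\mathbf T(\mathbf n,\mathbf n)\le2\cosh\rho_j\,\mathbf T(\partial_t,\mathbf n)$. The flux bound in (F2) gives (21). Interpolation covers the remaining $\nu$.

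Only indices with $\rho_j\le k+5$ occur. For $\nu_c\le\nu\le1$, the right side of (21) is therefore at most
$$Ce^{-\delta k}e^{\gamma\rho_j}\mu_{kj},\qquad\delta=\min(\nu-\nu_c,\ \gamma-\alpha).$$
By Lemma 8, $\sum\vec v_{kj}$ converges absolutely in $L^\infty\mathcal H^\nu$ for $\nu_c<\nu\le1$. In the decaying case it also converges for $\nu=\nu_c$.

Each $v_{kj}$ is a free wave for large $t$. For large $t$, the difference $u-\sum v_{kj}$ is a free wave with compactly supported finite-energy data. This proves (a), and shows that decaying solutions belong to $\mathcal S$. They have $J=0$ by Lemma 7.

If $u$ is not decaying, then $J\ge1$ for every sequence. By (5), $\sup m_{U(s)}$ is bounded below for large $s$. Since $2(p-1)\ge p+1$,
$$\iint|u|^{2(p-1)}dx\,dt\ge\iint_{s\ge s_0}|U|^{2(p-1)}dy\,ds=\infty .$$
So $u\notin\mathcal S$. This proves (d).

### Part (e)

For radial $U$, no profile in (b) can escape to infinity, since its rotated copies would contradict (9). So $\{U(s)\}$ is precompact in $L^{p+1}$, and its limit set is a connected set of radial profiles. It suffices to show that there are only countably many radial profiles.

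Let $Q_c$ be the regular solution of
$$Q''+2\coth\rho\,Q'+(1-\alpha^2)Q+f(Q)=0,\qquad Q(0)=c.$$
This damped oscillator tends to $0$, where the linearized decay rates are $1\pm\alpha>\frac12$. Hence $|Q_c|\le Ce^{-\rho/2}$, locally uniformly in $c$.

The function $w_c=Q_c\sinh\rho$ solves $w''=(\alpha^2-|Q_c|^{p-1})w$. This linear equation has a solution $j_c\sim e^{-\alpha\rho}$ that depends continuously on $c$. Any independent solution has $w'\notin L^2$. Since $\|Q\|_Y^2=4\pi\int(w'^2+\alpha^2w^2)$, every nonzero radial profile has its parameter in
$$\mathcal C=\{c\neq0:\ j_c(0)=0\}.$$
This set is closed and contains no small $c$.

Let $c_0\in\mathcal C$. Choose $\rho_1$ large, beyond the last zero of $Q_{c_0}$. The map $c\mapsto(w_c,w_c')(\rho_1)$ is real analytic near $c_0$. Away from zeros of $Q$ this is standard. Each zero is simple, and near it we can use $Q$ as the independent variable, which makes the equation analytic in the unknowns $(\rho,Q')$.

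The nonlinear solutions with $w\sim be^{-\alpha\rho}$, for $b$ near its nonzero value at $c_0$, are obtained by contraction on $[\rho_1,\infty)$. They depend analytically on $b$, and $\partial_bw(\rho_1)\ne0$. Their data at $\rho_1$ thus form a regular analytic arc. Near $c_0$, membership in $\mathcal C$ means that $(w_c,w_c')(\rho_1)$ lies on this arc.

So $\mathcal C$ is locally the zero set of an analytic function. Its accumulation points form an open and closed subset of $\mathbb R$ that omits $0$, so there are none. Theorem 1 is proved. ∎

## 7. Proof of Theorem 2

**(a)** Let $u$ be global, with conserved energy $E$. Put $P=\frac12\|u(t)\|_2^2$ and $w=P'^2/P$. Then
$$P''=\tfrac52\|u_t\|_2^2+\tfrac12\|\nabla u\|_2^2+\tfrac{p-2}{p+1}\|u\|_{p+1}^{p+1}-3E\ \ge\ \tfrac54w-3E. \tag{22}$$
Suppose that $P'>0$ and $w>24E_+$ at some time. Both inequalities persist, because $w'=(P'/P)(2P''-w)$. Then $P''\ge\frac98w$, so $P^{-1/8}$ is positive, concave and strictly decreasing, which is impossible. Hence
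$$P'\le(24E_+P)^{1/2}. \tag{23}$$
If $E<0$, then (22) and (23) are incompatible, so such data lie in $\mathcal B$.

Let $u_n$ be global solutions whose data converge to those of $u$, and suppose $T_+(u)<\infty$. By (23), the functions $P_n$ are uniformly bounded on bounded intervals. Testing (22) against a bump function bounds $u_n$ in $H^1\cap L^{p+1}$ on a time slab around $T_+(u)$.

Proposition 4 then bounds $\vec u_n(t)$ in $H^1\times L^2$, uniformly in $n$ and in $t$ near $T_+(u)$. The bound passes to $u$, contradicting (F1). So $\mathcal B$ is open.

The remaining assertions follow by connectedness, because $\mathcal S$ is open and the data $\lambda(u_0,u_1)$ have negative energy for large $\lambda$.

**(b)** Let $d_*=\inf_{\phi\ne0}\max_\lambda I(\lambda\phi)$, which is positive by (F3). Every nonzero profile has $I(Q)=(\frac12-\frac1{p+1})\int|Q|^{p+1}\ge d_*$. Testing the equation with the positive and negative parts of $Q$ shows that a sign-changing profile has $I(Q)\ge2d_*$.

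Consider the relatively open subset of $\mathcal T$ where $\mathcal E(s_0)<2d_*$. By (19), on this set $J=1$ and $Q_1$ has one sign. By the uniqueness theorem of [MS], $Q_1=\pm Q_*$ up to isometry.

To find smooth radial data in this set, choose a radial $\phi\in C_c^\infty(\mathbb H)\setminus\{0\}$ with $\max_\lambda I(\lambda\phi)<2d_*$. This is possible by rearrangement and density. For large $R$, the data of $\lambda\tau^{-a}\phi((t,x)/\tau)$ at $t_0$ lie in $X$. By (a), they lie in $\mathcal T$ for some $\lambda>0$.

On the surface $t=t_0$ we have $U=\lambda\phi$ and $U_s=0$. Integrating the local form of (3) between this surface and $s=s_0$ gives $\mathcal E(s_0)\le I(\lambda\phi)<2d_*$.

**(c)** We first show that a profile $Q$ that is odd under a reflection must vanish. This is a hyperbolic analogue of a theorem of Esteban and Lions [EL].

Take the reflection to be $\xi_1\mapsto-\xi_1$ in the half-space model. Approximation by odd functions shows that $q_0=Q1_{\xi_1>0}\in Y$. Let $q_h$ be its translate by $h>0$ in $\xi_1$; this translation is an isometry. Testing the equation with $q_0$ and $q_h$ gives
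$$\tfrac12\|q_h-q_0\|_Y^2=\int F(q_h)-F(q_0)-f(q_0)(q_h-q_0)\le C\int(|q_0|+|q_h|)^{p-1}|q_h-q_0|^2 .$$
By Hölder's inequality and (F3), the integral outside a large fixed ball is absorbed by the left side for small $h$. Inside the ball it is $O(h^2)$, because $Q\in C^2$.

Thus $\partial_{\xi_1}q_0\in H^1_{\rm loc}$, which forces $\partial_{\xi_1}Q=0$ on the mirror. So $q_0$ solves the profile equation on all of $\mathbb H$ and vanishes on an open set. Elliptic unique continuation gives $Q=0$.

Now let $u$ be odd in $x_1$. The profile in the proof of Theorem 1(c) is odd, hence zero, so $\|u(t)\|_{q_c}\to0$.

Suppose $J=1$ along some sequence. Then $U(s_n)\circ\Lambda_{1,n}\to Q_1$ strongly in $L^{p+1}$, and each term is odd under a reflection. If the mirrors leave every compact set, then $Q_1=0$. Otherwise a subsequence of them converges, so $Q_1$ is odd and again zero. Both cases contradict $Q_1\neq0$, so $J\ge2$. ∎

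## 8. Proof of Theorem 3

**A first decay bound.** Let $Z,Z'$ range over the translations, the Lorentz fields and $t\partial_t+x\cdot\nabla+a$. Then
$$\Box Zu=f'(u)Zu,\qquad \Box Z'Zu=f'(u)Z'Zu+f''(u)\,Zu\,Z'u .$$
Since $f'(u)\in L^2_{t,x}$, applying (F2) on finitely many time intervals gives $u,Zu\in L^4$. By Sobolev embedding, $u\in L^q$ for all $4\le q<\infty$. Hence $f''(u)\in L^4$, and $Z'Zu\in L^4$ as well.

The operator $\Delta_{\mathbb H}$ is a quadratic expression in the Lorentz fields. So $\tau u$ and $(\partial_s^2+\Delta_{\mathbb H})(\tau u)$ lie in $L^4(ds\,dy)$. By elliptic regularity, $\tau u$ is bounded and uniformly Hölder continuous in $(s,y)$. For $p=3$, interpolate this with the exponential decay in Lemma 8. In all cases,
$$|u|^{p-1}\le C\tau^{-2-2\delta}\quad\text{for some }\delta>0 .$$

**The sharp bound.** We use John's iteration [J]. Write $\sigma=t-|x|$ and $v=t+|x|$. Suppose $g$ is supported in $\sigma\ge1$ and $|g|\le\Psi(\sigma)v^{-2-\mu}$, with $\mu>0$. Positivity of $E_+$ and the radial d'Alembert formula give
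$$|E_+*g|\le C_\mu v^{-1}\sigma^{-\mu}\int_1^\sigma\Psi. \tag{24}$$
The free part of $u$ is $O(v^{-1})$ and vanishes for $\sigma>2R+1$.

Let $m(\sigma)$ be the supremum of $v|u|$ at fixed $\sigma$, at first restricted to $v\le v_1$. By (24),
$$m(\sigma)\le C\sigma^{-\delta}\Big(1+\int_1^\sigma\sigma'^{-1-\delta}m(\sigma')\,d\sigma'\Big).$$
Gronwall's inequality gives $m\le C\sigma^{-\delta}$, uniformly in $v_1$.

Next, (24) with $\mu=p-2$ gives $m\le C\sigma^{2-p}(1+\int_1^\sigma m^p)$. This improves $m\le C\sigma^{-\theta}$ to $m\le C\sigma^{-p\theta}$ whenever $p\theta<1$. After finitely many steps $m^p$ is integrable, and so $m\le C\sigma^{2-p}$.

**The limits.** Put $g=1_{t\ge t_0}f(u)$. The retarded potential is
$$E_+*g(t,x)=\frac1{4\pi}\int_1^{\sigma}\!\!\int_{S^2}\frac{r^2\,g(r+\sigma',r\omega)}{t-\sigma'-x\cdot\omega}\,d\omega\,d\sigma',\qquad r=\frac{(t-\sigma')^2-|x|^2}{2(t-\sigma'-x\cdot\omega)}. \tag{25}$$

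First fix $\sigma$ and let $x=|x|\omega_0$ with $|x|\to\infty$. Then $r\to(\sigma-\sigma')/(1-\omega_0\cdot\omega)$. Since $|g|\le C(1+r)^{-3}$, the integrand multiplied by $|x|$ is at most
$$\frac{Cr^{1/2}}{\sigma-\sigma'}\le C(\sigma-\sigma')^{-1/2}(1-\omega_0\cdot\omega)^{-1/2}.$$
This is integrable. The free part has a radiation field, so dominated convergence shows that $G$ exists. It satisfies $|G|\le m$.

Now let $\sigma\to\infty$. By (24), the region $\sigma'>\sigma/2$ contributes $o(t^{-1}\sigma^{2-p})$ to (25). In the remaining region, write the integrand as $r^pg\cdot k(\sigma',\omega)$, where
$$k(\sigma',\omega)=\frac{2^{p-2}(t-\sigma'-x\cdot\omega)^{p-3}}{((t-\sigma')^2-|x|^2)^{p-2}}\le Ct^{-1}\sigma^{2-p}.$$
For fixed $(\sigma',\omega)$, we have $k(\sigma',\omega)/k(0,\omega)\to1$ and $r\ge\sigma/4\to\infty$. Hence $r^pg\to f(G(\sigma',\omega))$, with the integrable majorant $m(\sigma')^p$. Dominated convergence gives the stated formula. ∎
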